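\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title[Simplex faces and the $g$-polynomial]{Simplex Faces and the Degree of the Toric $g$-Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $P$ be a convex polytope of dimension $d$, rational or not, and let $g(P)=1+g_1(P)q+g_2(P)q^2+\cdots$ be its toric $g$-polynomial (see \S1). Write $\delta(P)$ for the degree of $g(P)$. It lies between $0$ and $d/2$, and it is zero only for simplices. What must $P$ look like if $\delta(P)$ is small compared with $d$?

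For simplicial polytopes the answer is the generalized lower bound theorem, conjectured by McMullen and Walkup \cite{MW} and proved by Murai and Nevo \cite{MN}. If $d\ge 2k+2$, then $\delta(P)\le k$ exactly when $P$ is {\em $k$-stacked}, i.e.\ has a triangulation without new vertices and without interior simplices of codimension greater than $k$. Adiprasito, Burens and Nevo \cite{ABN} extended this to polytopes whose low-dimensional skeleton is simplicial, and found a topological necessary condition in general. Some hypothesis on the faces is needed for stackedness: an iterated pyramid over an octahedron has $\delta=1$ and is not $1$-stacked. For arbitrary polytopes the question goes back to Kalai's study of the case $\delta\le1$ in \cite{K1}.

Our main result, Theorem \ref{main}, has no hypothesis on the faces. It says that
\begin{center}
{\em every polytope $P$ has a simplex face of codimension at most $4\delta(P)$.}
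\end{center}
The bound depends neither on the dimension nor on the number of vertices. It has the right order of growth, since $4$ cannot be replaced by anything smaller than $2$. Read in the other direction, it is a nonvanishing theorem: if no $s$-dimensional face of $P$ is a simplex, then $g_i(P)>0$ for all $i\le (d-s+1)/4$. The nonnegativity of $g$-numbers has been used before to produce special faces of small {\em dimension} (see \cite{K3}, and \cite{DFGLZ} for recent work on such faces). Here their vanishing produces a face of small {\em codimension}. A result of the same flavor for Ehrhart $h^*$-polynomials is the Cayley theorem of Haase, Nill and Payne \cite{HNP}.

The proof goes through a structure theorem (Theorem \ref{structure}): every polytope becomes stacked after passing to the quotient by one face of dimension less than $4\delta(P)$. We show that the only obstructions to stackedness are the {\em critical\/} faces, which are the nonsimplex faces whose $g$-polynomial has the largest degree their dimension permits. A critical face has large degree in proportion to its dimension. Kalai's inequality $g(P)\ge g(F)g(P/F)$, proved by Braden and MacPherson \cite{BM}, then shows that dividing by it lowers $\delta$ at a proportional cost in dimension.

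These results stop short of a classification of the polytopes with $\delta(P)\le k$, and we do not know the best constant between $2$ and $4$. Stanley's conjecture \cite{S1} that $g(P)$ is an M-sequence is obtained here only for polytopes without critical faces.

The paper has two parts. In \S\S1--3 we state the combinatorial results, derive them from one theorem on triangulations, and give examples. That theorem is proved in \S\S4--5 using combinatorial intersection cohomology, and \S6 translates the results to toric varieties. The second part has a short introduction of its own.

\section{$g$-polynomials and triangulations}

The faces of a polytope $P$ include $\emptyset$ and $P$. We regard the empty polytope as a simplex of dimension $-1$. For a face $F$, the quotient $P/F$ is a polytope of dimension $\dim P-\dim F-1$ whose face lattice is the interval $[F,P]$. The polar of $P$ is denoted $P^*$.

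Following Stanley \cite{S1}, put $g(\emptyset)=1$. For $d=\dim P\ge0$, put
\[h(P)=\sum_{F<P}(q-1)^{d-1-\dim F}g(F),\]
and let $g(P)$ be the part of $(1-q)h(P)$ in degrees at most $d/2$. The symmetry $h_i(P)=h_{d-i}(P)$ gives
\begin{equation}\label{gh}
(1-q)h(P)=g(P)(q)-q^{d+1}g(P)(q^{-1}).
\end{equation}
For $d\ge 0$ the polytope $P$ has $g_1(P)+d+1$ vertices, so $\delta(P)=0$ if and only if $P$ is a simplex.

A {\em triangulation\/} $T$ of $P$ is a finite geometric simplicial complex with union $P$. We identify its simplices with their vertex sets, and write $T_F$ for its restriction to a face $F$. A simplex is {\em interior\/} if it does not lie in $\partial P$. The $h$-polynomial of $T$ is
\[h(T)=\sum_{\tau\in T}q^{|\tau|}(1-q)^{d+1-|\tau|}.\]

We will use the following known facts.

\begin{prop}\label{known} Let $P$ be any convex polytope.
\begin{enumerate}
\item[(a)] The coefficients of $g(P)$ are nonnegative.
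\item[(b)] For every face $F$ we have $g(P)\ge g(F)g(P/F)$, coefficient by coefficient. Hence $\delta(P)\ge\delta(F)+\delta(P/F)$.
\item[(c)] If $g_i(P)=0$, then $g_{i+1}(P)=0$ and $g_i(P^*)=0$. Hence $g_i(P)>0$ for $0\le i\le\delta(P)$, and $\delta(P^*)=\delta(P)$.
\item[(d)] For every triangulation $T$ of $P$ we have $g(P)\le h(T)$.
\item[(e)] The $g$-polynomial of a join is the product of the $g$-polynomials of the factors.
\end{enumerate}
\end{prop}

For rational polytopes, (a), (b) and (d) are in \cite{S1}, \cite{BM} and \cite{S2}. They hold for all polytopes by \cite{BBFK,BL,Ka}. Part (c) is due to Kalai and is proved in the appendix of \cite{Br}, which also gives an account of (a), (b) and (d). Part (e) is in \cite{K2}.

\begin{lemma}\label{count} Let $T$ be a triangulation of a nonempty $d$-polytope, and let $k$ be the degree of $h=h(T)$.
\begin{enumerate}
\item[(a)] The coefficients of $h$ are nonnegative, and $h(0)=1$.
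\item[(b)] The smallest interior simplices of $T$ have $d+1-k$ vertices.
\item[(c)] $T$ has $h(1)$ simplices of dimension $d$, and $h'(1)$ interior simplices of dimension $d-1$.
\end{enumerate}
\end{lemma}
\begin{proof} Part (a) holds because a triangulated ball is Cohen--Macaulay. The reciprocity law for balls reads
\[\sum_{\tau\ \mathrm{interior}}q^{|\tau|}(1-q)^{d+1-|\tau|}=q^{d+1}h(q^{-1}).\]
For both facts see \cite[Chapter II]{S3}. Comparing lowest terms gives (b).

If $f_i$ is the number of $i$-simplices, the definition of $h$ gives $h(1)=f_d$ and $h'(1)=(d+1)f_d-f_{d-1}$. A $(d-1)$-simplex lies in two $d$-simplices if it is interior, and in one otherwise. This proves (c).
\end{proof}

\section{Critical faces and simplex faces}

\begin{defn} A polytope $F$ is {\em critical\/} if it is not a simplex and $\dim F\le 2\delta(F)+1$. A polytope is {\em tame\/} if none of its faces, including itself, is critical. A triangulation $T$ of $P$ is {\em small\/} if $h(T_F)=g(F)$ for every face $F$ of $P$.
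\end{defn}

Thus an $e$-polytope $F$ is critical exactly when $e\ge2$ and $g_{\lfloor e/2\rfloor}(F)\ne0$. Triangulations whose $h$-polynomial is $g(P)$ were studied by Bayer \cite{Ba}. Comparing linear terms shows that a small triangulation has no new vertices. By Lemma \ref{count}(b), it exhibits $P$ as a $\delta(P)$-stacked polytope.

The next theorem will be proved in \S5.

\begin{thm}\label{tame} A tame polytope has exactly one small triangulation.
\end{thm}

It matters that the hypothesis compares each face with its own degree. If we required instead that all faces of dimension at most $2\delta(P)+1$ be simplices, the argument below would only give a bound quadratic in $\delta(P)$.

\begin{thm}\label{structure} Every polytope $P$ has a face $F$ such that $P/F$ is tame and
\[\dim F+1\le 4\bigl(\delta(P)-\delta(P/F)\bigr).\]
In particular, $P/F$ is $\delta(P/F)$-stacked.
\end{thm}
\begin{proof} We use induction on $\dim P$. If $P$ is tame, take $F=\emptyset$. Otherwise let $G$ be a critical face. Then $\delta(G)\ge1$, so Proposition \ref{known}(b) gives
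\[\dim G+1\le2\delta(G)+2\le4\delta(G)\le4\bigl(\delta(P)-\delta(P/G)\bigr).\]
The polytope $P/G$ has smaller dimension than $P$. By induction there is a face $F\ge G$ of $P$ such that $P/F$ is tame and
\[\dim F-\dim G\le4\bigl(\delta(P/G)-\delta(P/F)\bigr).\]
Now add the two inequalities. The last assertion follows from Theorem \ref{tame}.
\end{proof}

Next we find a corner at which a stacked polytope looks like a simplex.

\begin{prop}\label{corner} Suppose that a polytope $Q$ has a triangulation $T$ with $\deg h(T)=k\ge1$. Then $Q$ has a face $G$ such that $\dim G+1\le2k-1$ and $Q/G$ is a simplex.
\end{prop}
\begin{proof} Put $h=h(T)$. By Lemma \ref{count}(c), a maximal simplex of $T$ has on average $2h'(1)/h(1)$ interior facets. By Lemma \ref{count}(a), this is less than $2k$. Choose a maximal simplex $C$ with $s\le2k-1$ interior facets. Since $h(1)>1$, we have $C\ne Q$, and so $s\ge1$.

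Let $W$ be the set of vertices of $C$ opposite to its interior facets, and let $p$ be the barycenter of $W$. The facets of $C$ containing $p$ are those opposite to the vertices not in $W$. Each of them lies in $\partial Q$, and therefore spans a supporting hyperplane of $Q$. It follows that $Q$ is contained in the tangent cone of $C$ at $p$. As $C\subset Q$, the two polytopes have the same tangent cone at $p$.

This cone is the product of a linear space of dimension $s-1$ and a simplicial cone. So the face $G$ of $Q$ whose relative interior contains $p$ has dimension $s-1$, and $Q/G$ is a simplex.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main} Let $P$ be a convex $d$-polytope with $g_{k+1}(P)=0$, where $k\ge0$.
\begin{enumerate}
\item[(a)] $P$ has a face $E$ with $\dim E<4k$ such that $P/E$ is a simplex.
\item[(b)] $P$ has a face of dimension at least $d-4k$ which is a simplex.
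\end{enumerate}
\end{thm}
\begin{proof} By Proposition \ref{known}(c) we have $\delta(P)\le k$. Let $F$ be the face given by Theorem \ref{structure}, and put $j=\delta(P/F)$. If $j=0$, take $E=F$.

If $j\ge1$, Theorem \ref{tame} gives a triangulation of $P/F$ whose $h$-polynomial has degree $j$. By Proposition \ref{corner} there is a face $E\ge F$ of $P$ such that $P/E$ is a simplex and $\dim E-\dim F\le2j-1$. Then
\[\dim E+1\le4(k-j)+2j-1\le4k.\]
This proves (a).

We also have $g_{k+1}(P^*)=0$, by Proposition \ref{known}(c). Apply (a) to $P^*$, obtaining a face $E$. The face of $P$ dual to $E$ is combinatorially polar to the simplex $P^*/E$, and its dimension is $d-1-\dim E\ge d-4k$.
\end{proof}

\begin{cor}\label{nonvan} If no $s$-dimensional face of the $d$-polytope $P$ is a simplex, then $g_i(P)>0$ for $0\le i\le\lceil (d-s+1)/4\rceil$. In particular, a $d$-polytope without triangular faces has $g_i(P)>0$ for $0\le i\le\lceil(d-1)/4\rceil$.
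\end{cor}
\begin{proof} All simplex faces of $P$ have dimension at most $s-1$, so Theorem \ref{main} gives $d-4\delta(P)\le s-1$. Now use Proposition \ref{known}(c).
\end{proof}

\section{Examples and further consequences}

Nothing in this section is needed later.

First, the constant in Theorem \ref{main} cannot be lowered below $2$.

\begin{prop} For every $k\ge1$ and $d\ge4k-1$ there is a $d$-polytope $P$ with $\delta(P)=k$ whose largest simplex faces have codimension $2k$.
\end{prop}
\begin{proof} Take the join of $k$ three-dimensional cubes and a simplex with $d+1-4k$ vertices. By Proposition \ref{known}(e), its $g$-polynomial is $(1+4q)^k$. A face of a join is a simplex exactly when it meets every factor in a simplex. The largest simplex faces of a cube are its edges, so each cube contributes $2$ to the codimension.
\end{proof}

Second, both parities of dimension are needed in the definition of a critical polytope. Let $k\ge1$. The free sum of two $k$-simplices has dimension $2k$ and $g$-polynomial $1+q+\dots+q^k$. It has two small triangulations, obtained by joining one summand to the boundary of the other.

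The cross-polytope of dimension $2k+1$ also has $\delta=k$, and it has no small triangulation. In fact it is not $k$-stacked: any $2k+2$ of its vertices include an antipodal pair, which spans an interior edge of codimension $2k$. Joining this edge to the apexes shows that no iterated pyramid over it is $k$-stacked either. So the quotient in Theorem \ref{structure} cannot be omitted, however large the dimension.

Next we record what Theorem \ref{tame} says about tame polytopes themselves.

\begin{cor}\label{glbt} Let $P$ be tame. Then the coefficients of $g(P)$ form an M-sequence, and for every $k\ge0$ we have $g_{k+1}(P)=0$ if and only if $P$ is $k$-stacked.
\end{cor}
\begin{proof} By Theorem \ref{tame}, $g(P)$ is the $h$-polynomial of a Cohen--Macaulay simplicial complex, so its coefficients form an M-sequence \cite[Chapter II]{S3}. If $g_{k+1}(P)=0$, the small triangulation shows that $P$ is $k$-stacked. The converse follows from Lemma \ref{count}(b) and Proposition \ref{known}(d).
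\end{proof}

Suppose that $g_{k+1}(P)=0$ and that every face of dimension at most $2k+1$ is a simplex. Then $P$ is tame, since all its faces have $\delta\le k$. In this way one recovers the theorem of \cite{MN} and the extension to simplicial skeleta of \cite{ABN}.

Tameness is a weaker condition. The quantity $\dim F+1-2\delta(F)$ is nonnegative and additive under joins, and $P$ is tame exactly when it is at least $3$ on all nonsimplex faces. So joins of tame polytopes are tame. For instance, the join of $k$ bipyramids over a tetrahedron is tame and has $\delta=k$, although some of its $4$-dimensional faces are not simplices.

\section*{Introduction to \S\S4--6}

It remains to prove Theorem \ref{tame}. By induction the boundary of a tame polytope $P$ has a triangulation $\Sigma$ which is small on every proper face. The face ring of $\Sigma$ is then the combinatorial intersection cohomology module of $\partial P$, and the module of $P$ itself is its minimal free cover. When $P$ is not critical, the two agree up to two degrees beyond the generators. We show in \S4 that this is enough to lift the ring structure to the cover. In \S5 we identify the lifted ring as the face ring of a triangulation of $P$.

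The complex we obtain is the one used by Murai and Nevo \cite{MN}, and our proof that it is embedded adapts theirs. Their algebraic step uses generic initial ideals. The idea of lifting multiplication by the variables instead also appears, for simplicial spheres, in \cite{LR}.

\section{Lifting ring structures}

Let $S$ be a polynomial ring over $\R$ in finitely many variables of degree one, and let $A\subset S$ be a subring generated by linear forms. For a graded $A$-module $M$, put $\ol M=M/A_+M$, where $A_+$ is the ideal of elements of positive degree. A {\em minimal free cover\/} of a finitely generated $M$ is a degree-preserving map $\pi\colon L\to M$ from a finitely generated free graded $A$-module which induces an isomorphism $\ol L\cong\ol M$. It is surjective by Nakayama's lemma.

\begin{lemma}\label{gens} Let $J\subset S$ be a homogeneous ideal. If $S/J$ is free over $A$ and $\ol{S/J}$ vanishes in degrees greater than $k$, then $J$ is generated in degrees at most $k+1$.
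\end{lemma}
\begin{proof} By freeness, the sequence $0\to\ol J\to\ol S\to\ol{S/J}\to0$ is exact. Thus $\ol J$ is an ideal of the polynomial ring $\ol S$ which contains all forms of degree $k+1$. Such an ideal is generated in degrees at most $k+1$. By Nakayama's lemma, homogeneous lifts of its generators generate $J$.
\end{proof}

\begin{prop}\label{lift} Let $I\subset S$ be a proper homogeneous ideal, and suppose that $\ol{S/I}$ vanishes in degrees greater than $k$. Let $\pi\colon L\to S/I$ be a minimal free cover, and suppose that $\pi$ is injective in degrees at most $k+2$. Let $J$ be the ideal generated by the elements of $I$ of degree at most $k+1$. Then there is an isomorphism of graded $A$-modules $L\cong S/J$ which carries $\pi$ to the quotient map $S/J\to S/I$.
\end{prop}
\begin{proof} The module $L$ has a homogeneous basis in degrees at most $k$. Evaluating on this basis, we see:
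\begin{itemize}
\item[$(*)$] if $\phi$ is a homogeneous $A$-linear endomorphism of $L$ of degree at most $2$, and $\pi\phi=0$, then $\phi=0$.
\end{itemize}

Let $x\in S$ be a linear form. Since $L$ is free and $\pi$ is surjective, there is an $A$-linear endomorphism $\hat x$ of $L$ of degree one with $\pi\hat x=x\pi$. By $(*)$ it is unique. Hence it depends linearly on $x$, and it is multiplication by $x$ when $x\in A$. For two linear forms $x,y$ we have
\[\pi(\hat x\hat y-\hat y\hat x)=(xy-yx)\pi=0,\]
so $\hat x$ and $\hat y$ commute, again by $(*)$. These operators therefore extend the $A$-module structure of $L$ to an $S$-module structure, for which $\pi$ is $S$-linear.

Let $e\in L$ be the element of degree zero with $\pi(e)=1$. The submodule $Se$ maps onto $S/I$, and $\pi$ is injective in degrees at most $k$. So $Se$ contains the basis of $L$, and $L=Se\cong S/J'$ for a homogeneous ideal $J'\subset I$. The ideals $J'$ and $I$ agree in degrees at most $k+2$, and $J'$ is generated in degrees at most $k+1$ by Lemma \ref{gens}. Hence $J'=J$.
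\end{proof}

\section{Small triangulations}

Place the $d$-polytope $P$ in an affine hyperplane of $\R^{d+1}$ which misses the origin. For a face $F$, let $A_F$ be the ring of polynomial functions on the linear span of $F$, with linear functions in degree one. It is a quotient of $A=A_P$.

We recall what we need from \cite{BBFK,BL}; see also \cite[\S2]{Br}. A {\em minimal extension sheaf\/} on $\partial P$ consists of a graded $A_F$-module $\cL(F)$ for each face $F<P$, together with compatible $A$-linear restriction maps $\cL(F)\to\cL(G)$ for $G\le F$. Write
\[\cL(\partial F)=\varprojlim_{G<F}\cL(G).\]
It is required that $\cL(\emptyset)=\R$, and that $\cL(F)\to\cL(\partial F)$ be a minimal free cover over $A_F$ for $F\ne\emptyset$. Such a sheaf exists and is unique up to isomorphism. Its connection with the $g$-polynomial rests on Karu's hard Lefschetz theorem \cite{Ka}.

\begin{prop}[\cite{BBFK,BL,Ka}]\label{IH} The $A$-module $\cL(\partial P)$ has Hilbert series $h(P)/(1-q)^d$, and $\ol{\cL(\partial P)}$ has Hilbert series $g(P)$.
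\end{prop}

Let $S$ be the polynomial ring with a variable $x_v$ for each vertex $v$ of $P$. We embed $A$ in $S$ by sending a linear function $a$ to $\sum_va(v)x_v$. For a simplicial complex $\Gamma$ on a set of vertices of $P$, the face ring $\R[\Gamma]$ is the quotient of $S$ by the monomials whose support is not in $\Gamma$. It has a basis consisting of the remaining monomials.

Suppose that $\Gamma$ is a small triangulation of a face $F$. Then $A$ acts on $\R[\Gamma]$ through $A_F$. The linear functions in $A_F$ give a system of parameters, since the vertices of each maximal simplex form a basis of the span of $F$. As $\Gamma$ is Cohen--Macaulay, $\R[\Gamma]$ is free over $A_F$, and $\ol{\R[\Gamma]}$ has Hilbert series $h(\Gamma)=g(F)$. Applying Lemma \ref{gens} to $F$ in place of $P$ gives the following.

\begin{lemma}\label{nonfaces} Let $\Gamma$ be a small triangulation of $F$, and let $k\ge\delta(F)$. A set of vertices of $F$ belongs to $\Gamma$ if and only if all its subsets with at most $k+1$ elements do.\qed
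\end{lemma}

\begin{lemma}\label{boundary} Let $\Sigma$ be a triangulation of $\partial P$ whose restriction $\Sigma_F$ to every face $F<P$ is small. Then $\R[\Sigma]\cong\cL(\partial P)$ as graded $A$-modules.
\end{lemma}
\begin{proof} Consider the rings $\R[\Sigma_F]$ with their natural surjections. Among the faces containing a given simplex of $\Sigma$ there is a least one. Arguing one monomial at a time, we see that for $\emptyset\ne F\le P$
\[\varprojlim_{G<F}\R[\Sigma_G]=\R[\Sigma_{\partial F}],\]
where $\Sigma_{\partial F}$ is the restriction of $\Sigma$ to $\partial F$. It is therefore enough to show that $F\mapsto\R[\Sigma_F]$ is a minimal extension sheaf.

Let $\emptyset\ne F<P$. We have seen that $\R[\Sigma_F]$ is free over $A_F$, with generators in degrees at most $\delta(F)$. The map $\R[\Sigma_F]\to\R[\Sigma_{\partial F}]$ is surjective, and its kernel is spanned by the monomials whose supports are interior simplices of $\Sigma_F$. By Lemma \ref{count}(b), these have degree at least $\dim F+1-\delta(F)$, which exceeds $\delta(F)$. So the kernel maps to zero in $\ol{\R[\Sigma_F]}$, and the map is a minimal free cover.
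\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}] We use induction on $d=\dim P$. A simplex has only one triangulation without new vertices, and it is small. So suppose that $P$ is tame and not a simplex, and put $k=\delta(P)$. Since $P$ is not critical,
\begin{equation}\label{room}
d\ge2k+2.
\end{equation}

Every proper face of $P$ is tame, and so has a unique small triangulation. The restriction of a small triangulation to a face is small, so uniqueness makes these triangulations agree on common faces. Together they form a triangulation $\Sigma$ of $\partial P$. Define an abstract simplicial complex on the vertices of $P$ by
\[T=\{\,W\mid\text{every subset of $W$ with at most $k+1$ elements is in }\Sigma\,\}.\]
It contains $\Sigma$. We will show that it is the required triangulation.

First we compute its face ring. Let $\pi\colon L\to\R[\Sigma]$ be a minimal free cover over $A$. By Lemma \ref{boundary} and Proposition \ref{IH}, the Hilbert series of $\ol L$ is $g(P)$. Using \eqref{gh}, the kernel of $\pi$ has Hilbert series
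\[\frac{g(P)}{(1-q)^{d+1}}-\frac{h(P)}{(1-q)^d}=\frac{q^{d+1}g(P)(q^{-1})}{(1-q)^{d+1}}.\]
Thus $\pi$ is injective in degrees at most $d-k$, and $d-k\ge k+2$ by \eqref{room}. Proposition \ref{lift} now identifies $\pi$ with the map $\R[T]\to\R[\Sigma]$. This has three consequences.
\begin{enumerate}
\item[(i)] $\R[T]$ is a finitely generated free $A$-module. So $T$ is a Cohen--Macaulay complex of dimension $d$, and $h(T)=g(P)$.
\item[(ii)] Every $W\in T$ is affinely independent. Indeed, the quotient $\R[x_v:v\in W]$ of $\R[T]$ is finite over $A$, so the linear forms in $A$ span its degree one part.
\item[(iii)] Every $W\in T$ with $|W|\le d-k$ belongs to $\Sigma$.
\end{enumerate}

Next we show that the simplices $\conv W$, $W\in T$, form a geometric complex. If not, there is a nonzero affine dependence whose positive and negative supports both belong to $T$. Every dependence is a sum of minimal dependences whose signs conform to its own, so we may take it to be minimal. We obtain disjoint nonempty sets $W_+,W_-\in T$ with $|W_+|+|W_-|\le d+2$, whose convex hulls have a common relative interior point $p$. Say $|W_+|\le|W_-|$. By \eqref{room},
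\[|W_+|\le d/2+1\le d-k.\]
By (iii), $W_+$ lies in a proper face $F$ of $P$. Then $p\in F$, and since $F$ is a face, $W_-$ lies in $F$ too.

Each subset of $W_+$ or of $W_-$ with at most $k+1$ elements is a simplex of $\Sigma$ lying in $F$, so it belongs to $\Sigma_F$. Proposition \ref{known}(b) gives $\delta(F)\le k$. By Lemma \ref{nonfaces}, both $W_+$ and $W_-$ belong to $\Sigma_F$. This is a contradiction, because distinct simplices of a triangulation have disjoint relative interiors.

So $T$ is a geometric complex, and its union $|T|$ lies between $\partial P$ and $P$. If $|T|$ missed an interior point of $P$, radial projection from that point would retract $|T|$ onto the $(d-1)$-sphere $\partial P$. But $H_{d-1}(|T|;\R)=0$, by (i) and Reisner's criterion. Hence $T$ triangulates $P$. It restricts to $\Sigma$ on the boundary and has $h(T)=g(P)$, so it is small.

Finally, let $T'$ be any small triangulation of $P$. By induction it restricts to $\Sigma$ on $\partial P$. By Lemma \ref{count}(b) and \eqref{room}, its simplices with at most $k+1$ vertices are exactly those of $\Sigma$. Lemma \ref{nonfaces} then gives $T'=T$.
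\end{proof}

\section{Toric singularities}

Suppose now that $P$ is rational, and let $X_P$ be the affine toric variety of the cone over $P$. It has dimension $d+1$, and $g_i(P)$ is the dimension of $IH^{2i}(X_P;\Q)$. A face $F$ gives an orbit $O_F$ of codimension $\dim F+1$. The variety $X_P$ is locally a product $O_F\times X_F$ along this orbit, and the orbit closure is the toric variety of a cone over $P/F$; see \cite[\S6]{BM}. The toric variety of a simplicial cone is a quotient of affine space by a finite abelian group.

Recall that a proper birational map is {\em small\/} if, for every $r\ge1$, the locus where its fibers have dimension at least $r$ has codimension greater than $2r$.

\begin{thm} Suppose that $IH^{2k+2}(X_P;\Q)=0$.
\begin{enumerate}
\item[(a)] There is an orbit of dimension at most $4k$ along which $X_P$ has only finite quotient singularities.
\item[(b)] There is an orbit closure of codimension at most $4k$ which is a finite quotient of affine space.
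\item[(c)] If $P$ is tame, there is a small proper birational toric map $\widetilde X\to X_P$ with fibers of dimension at most $k$, where $\widetilde X$ has only finite quotient singularities.
\end{enumerate}
\end{thm}
\begin{proof} Parts (a) and (b) restate parts (b) and (a) of Theorem \ref{main}. For (c), let $\widetilde X$ be the toric variety of the fan over the small triangulation $T$. For a nonempty face $F$, the dimension of a fiber over $O_F$ is the largest codimension in $F$ of an interior simplex of $T_F$. By Lemma \ref{count}(b) this equals $\delta(F)$. It is at most $k$, and it is less than half of $\dim F+1$, the codimension of $O_F$.
\end{proof}

The map in (c) is not asserted to be projective.

\end{document}
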